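\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\A}{\mathbb A}
\newcommand{\Wh}{\mathcal W}
\newcommand{\vp}{\varpi}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\g}{\mathfrak g}

\begin{document}

\title{Periods and Whittaker Coefficients of Sextic and Quartic Metaplectic Cusp Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The squarefree Whittaker coefficients of a cusp form on the $n$-fold cover of $SL_2$ are not determined by the Hecke relations. For $n=2$ they are computed by the formulas of Shintani and Waldspurger. We prove such formulas for $n=6$ and $n=4$. For a sextic cusp form which occurs in a product of Jacobi and cubic theta functions, the $m$-th coefficient, including its argument, is a period of cubic cusp forms against the cubic theta function of the field $F(\sqrt m)$. For a quartic cusp form, the squared modulus of the $m$-th coefficient is a period of a quadratic twist of its Shimura lift against the theta function on the double cover of $GL_3$. In both cases we exclude forms having the Hecke eigenvalues of a theta function. The theta functions that appear have explicit Fourier expansions.
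\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a number field containing the $n$-th roots of unity, and let $f$ be a cuspidal Hecke eigenform on the $n$-fold cover of $SL_2(\A)$. Flicker's correspondence \cite{Fl} accounts for the eigenvalues of $f$. It says nothing about the Whittaker coefficients $a_f(m)$ at squarefree $m$, which the Hecke operators do not relate to one another. One would like to know what these numbers are.

For $n=2$ there are two answers. Shintani \cite{Sh} expresses $a_f(m)$ as a period of a form on $PGL_2$ attached to the field $F(\sqrt m)$. Waldspurger \cite{W} and Kohnen and Zagier \cite{KZ} express $|a_f(m)|^2$ as a period of a quadratic twist of that form, namely a central $L$-value. For $n=3$ the coefficients are related to a period by the work of Ginzburg, Rallis and Soudry \cite{GRS} and of Mao and Rallis \cite{MR}. We know of no such formula in the literature for $n>3$; compare the introduction of \cite{FO}.

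The degrees $4$ and $6$ are singled out by the conjectures of Patterson \cite{Pa} and of Chinta, Friedberg and Hoffstein \cite{CFH} on the coefficients of the residual theta functions. Friedberg and Ginzburg \cite{FG1} approached these conjectures by descending theta functions from larger groups, and drew attention to the lack of information about cusp forms. Their later theta lifts \cite{FG2,FG3} give criteria for genericity in terms of periods against theta functions.

Here we obtain exact formulas for cusp forms in these two degrees. We too start from theta functions on larger groups, but we restrict them to a group of rank one and study the cuspidal part of the restriction. Let $m$ be squarefree and lie in a fixed square class at the bad places, and let $\|m\|$ be its norm. For $n=6$, Theorem~\ref{sextic} has the shape
\begin{equation}\label{intro1}
a_f(m)=\|m\|^{1/4}\int\limits_{PGL_2(F)\backslash PGL_2(\A)}\theta^{(3)}_{F(\sqrt m)}(h)\,\varphi(h)\,dh.
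\end{equation}
Here $\theta^{(3)}_{F(\sqrt m)}$ is the cubic theta function of the quadratic extension, and $\varphi$ is a cubic cusp form with the Hecke eigenvalues of $f$. For $n=4$, Theorem~\ref{quartic} has the shape
\begin{equation}\label{intro2}
|a_f(m)|^2=\frac{\prod_{v\mid m}(q_v+1)}{\|m\|^{1/2}}\int\limits_{PGL_2(F)\backslash PGL_2(\A)}\theta\big(\mathrm{Sym}^2(h)\diag(m,1,1)\big)\,\varphi(h)\,\chi_m(\det h)\,dh.
\end{equation}
Now $\theta$ is a theta function on the double cover of $GL_3$, translated at the primes dividing $m$. The form $\varphi$ lies in the Shimura lift of $f$, and $\chi_m$ is the quadratic character attached to $m$. In the precise statements each right side is a finite sum of such integrals, with data independent of $m$, and \eqref{intro1} carries a Weil factor from the bad places.

Formula \eqref{intro1} comes from a term by term comparison of two sums of cubic Gauss sums. One is the $m$-th coefficient of the product of the Jacobi and cubic theta functions, with moduli $m-t^2$. The other is the first coefficient of the restriction of $\theta^{(3)}_{F(\sqrt m)}$, with moduli $t+\sqrt m$. We show that the equality survives the application of all Hecke operators, sextic on one side and cubic on the other, even at the primes dividing $m$. The classical model for this is Selberg's computation of the Shimura lift of the product of a theta function and an eigenform; see \cite{Ci}, and the use of restricted Hilbert Eisenstein series in \cite{KZ}.

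For \eqref{intro2} we compare the restriction of $\theta$ with a quartic Poincar\'e series. This follows the relative trace formulas of Jacquet \cite{J} and Mao and Rallis \cite{MR}, and the way Baruch and Mao \cite{BM} derive explicit formulas from the first of these. Identity \eqref{finite} below plays the part that Sali\'e's formula plays for $n=2$ and the identity of Duke and Iwaniec \cite{DI} plays for $n=3$.

Two limitations should be stated. Both theorems exclude the Hecke eigenvalues of theta functions, so we do not prove the conjectures of \cite{Pa,CFH,FG1}. Also, Theorem~\ref{sextic} requires that the representation generated by $f$ not be orthogonal to all products of Jacobi and cubic theta functions. We show that infinitely many representations meet this condition, but we do not characterize them. Theorem~\ref{quartic} has no such hypothesis.

\section{Notations and Preliminaries}

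\subsection{Basic Notations}
Let $n=4$ or $6$. The field $F$ is then totally complex. Fix a nontrivial character $\psi$ of $F\backslash\A$ and use self-dual additive measures. Write $(\,,\,)_k$ for the Hilbert symbol of order $k$, with $(\,,\,)_6=(\,,\,)_2(\,,\,)_3$. Let $S$ be a finite set of places containing the infinite places, those dividing $n$, and those where $\psi$ ramifies. For $v\notin S$ we write $O$, $\vp$, $q$ for the integers, a uniformizer and the order of the residue field. On $O^\times$ put
$$\chi(u)=(u,\vp)_2,\qquad \rho(u)=(u,\vp)_3,\qquad \eta(u)=(u,\vp)_n,$$
and for a character $\omega$ modulo $\vp$ put $\g(\omega)=q^{-1/2}\sum_{u\bmod\vp}\omega(u)\psi(u/\vp)$.

Let $X(g)$ be the lower left entry of $g\in GL_2$ if it is nonzero, and the lower right entry otherwise. The cover $GL_2^{(k)}$ is defined by Kubota's cocycle
$$\sigma_k(g,g')=\left(\frac{X(gg')}{X(g)},\frac{X(gg')}{X(g')\det g}\right)_k .$$
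Let $G=SL_2$, let $G^{(k)}$ be its inverse image, and let $N$ be the upper unipotent subgroup. We lift the matrices
$$x_+(y)=\begin{pmatrix}1&y\\&1\end{pmatrix},\quad x_-(y)=\begin{pmatrix}1&\\y&1\end{pmatrix},\quad w_c=\begin{pmatrix}&-1/c\\c&\end{pmatrix},$$
$d(t)=\diag(t,1/t)$ and $a(t)=\diag(t,1)$ by the trivial section. The cocycle gives
\begin{align}
&d(t)d(t')=(t',t)_k\,d(tt'),\qquad w_c=d(1/c)w_1=w_1d(c),\notag\\
&w_c\,x_+(y)=(-c,X)_k\,x_+(-X/c)\,d(X)\,x_-(1/y),&&X=1/(cy),\label{iwasawa}\\
&x_+(y)\,d(t)=(z,t)_k\,x_-(1/y)\,d(-z)\,w_1\,x_-(t/z),&&z=y/t.\label{cartan}
\end{align}
When $n=6$ we also use the covers $H^{\pm}$ of $GL_2$ with cocycles $[\sigma_3(g,g')(\det g,\det g')_3^2]^{\pm1}$. The scalar matrices form a central subgroup of $H^\pm$, and functions on $H^\pm$ are assumed invariant under it. All functions on covers are genuine. For $v\notin S$, $K_v$ denotes the standard lift of the integral points of the group at hand. It has volume one, and $K^S=\prod_{v\notin S}K_v$.

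For an automorphic function $f$ put
$$\Wh_m(f)=\int_{F\backslash\A}f(x_+(y))\,\psi(-my)\,dy.$$
Call $m\in F^\times$ \emph{squarefree} if $v(m)\in\{0,1\}$ for all $v\notin S$, and put $\|m\|=|m|_S$. Fix $\mu\in F_S^\times$. If $m=\mu\kappa^2$ with $\kappa\in F_S^\times$, the normalized coefficient of a $K^S$-invariant form $f$ on $G^{(n)}$ is
$$a_f(m)=\|m\|^{1/2}\,\Wh_m\big(R(d(\kappa)^{-1})f\big),$$
where $R$ is right translation. If $f$ has a central character, the choice of $\kappa$ changes this only by a root of unity.

\subsection{Hecke Operators}
Let $v\notin S$ and $\nu=n/2$. On $G^{(n)}$ let $T=T_v$ be $\varepsilon q^{-\nu}$ times the sum of the right translations over $K_vd(\vp^\nu)K_v/K_v$, where $\varepsilon=\chi(2)$ for $n=4$ and $\varepsilon=\g(\chi)$ for $n=6$. On $H^\pm$ use $a(\vp^3)$ and the factor $q^{-3/2}$. On $PGL_2$ use $a(\vp)$ and the factor $q^{-1/2}$. These operators are self-adjoint. Define polynomials by
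$$P_0=1,\quad P_1=X,\quad P_2=X^2-1-q^{-1},\quad P_{k+1}=XP_k-P_{k-1}\quad(k\ge2).$$

Let $\gamma$ be the Weil factor, so that the Weil representation of $G^{(2)}$ is given by
\begin{equation}\label{weil}
x_+(y)\phi(x)=\psi(yx^2)\phi(x),\qquad d(t)\phi(x)=\gamma(t)|t|^{1/2}\phi(tx).
\end{equation}
Then $\gamma(\vp^j)$ is $1$ for even $j$ and $\g(\chi)^{-1}$ for odd $j$.

\begin{lemma}\label{hecke}
Let $\Psi$ be right $K_v$-invariant with $\Psi(x_+(y)g)=\psi(my)\Psi(g)$. Consider the following cases, in the last of which $T$ is to be replaced by $\chi(2)T$.
$$\begin{array}{llllll}
&\text{group}&m&f_j&b&\beta\\
\text{\rm(i)}&G^{(6)}&\text{unit}&q^j\gamma(\vp^j)^{-1}\Psi(d(\vp^j))&2&\chi(m)\bar\rho(4m)\g(\bar\rho)^2\\
\text{\rm(ii)}&G^{(6)}&\vp&q^j\gamma(\vp^j)^{-1}\Psi(d(\vp^j))&1&\g(\bar\rho)\\
\text{\rm(iii)}&H^\pm&1&q^{j/2}\Psi(a(\vp^j))&1&\g(\rho^{\pm1})\\
\text{\rm(iv)}&G^{(4)}&1&q^j\Psi(d(\vp^j))&1&\g(\eta)
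\end{array}$$
Then $f_j=0$ for $j<0$. For $j\ge0$, except $j=1$ in case {\rm(i)},
\begin{equation}\label{rec}
(Tf)_j=f_{j+\nu}+f_{j-\nu}+q^{-1/2}\big(\beta\,1_{j=0}\,f_b+\bar\beta\,1_{j=b}\,f_0\big).
\end{equation}
Consequently $(P_k(T)\Psi)(1)=f_{k\nu}+q^{-1/2}\beta f_{k\nu-\nu+b}$ for $k\ge1$.
\end{lemma}

\begin{proof}
By \eqref{cartan}, representatives for $K_vd(\vp^\nu)K_v/K_v$ are $d(\vp^{-\nu})$, the elements $x_+(y)d(\vp^\nu)$ with $y\in O/\vp^{2\nu}$, and
$$\eta((-1)^\nu u)^{\nu-i}\,x_+(\vp^{i-\nu}u)\,d(\vp^i),\qquad |i|<\nu,\quad u\in(O/\vp^{\nu+i})^\times .$$
Evaluate $T\Psi$ at $d(\vp^j)$. The first two kinds give $f_{j-\nu}$ and $f_{j+\nu}$. Since $\eta^{\nu-i}$ is nontrivial of conductor $\vp$, the sum over $u$ vanishes unless $2j+i-\nu+v(m)=-1$. It is then a Gauss sum.

In case (i) this happens for $(j,i)=(0,2),(1,0),(2,-2)$, and we find $\beta=\bar\eta(m)\g(\eta)/\g(\chi)$. The Hasse--Davenport relation $\g(\rho)\g(\rho\chi)=\bar\rho(4)\g(\bar\rho)\g(\chi)$ converts this to the stated value. In cases (ii) and (iv) the pairs are $(0,1)$ and $(1,-1)$, and $\beta=\g(\eta^{\nu-1})$.

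On $H^\pm$ the intermediate representatives modulo scalars are
$$\rho(u)^{\pm1}x_+(u/\vp)a(\vp)\ \ (u\bmod\vp^2),\qquad \rho(u)^{\mp1}x_+(u/\vp^2)a(\vp^{-1})\ \ (u\bmod\vp),$$
with $u$ a unit. Indeed for $u=1$ all cubic symbols involved are trivial, and the general case follows on conjugating by $a(u)$. This gives (iii). The last assertion follows from \eqref{rec} by induction, since $|\beta|=1$.
\end{proof}

The same computation gives $(Tf)_j=f_{j+\nu}+f_{j-\nu}$ for all $j$ when $\Psi$ is left $N$-invariant.

\subsection{Two Spectral Lemmas}
Put $\Delta_v(X)=X^2-(q+2+q^{-1})$. A smooth $K^S$-invariant automorphic function $u$ on $G^{(n)}$, $H^\pm$ or $PGL_2$ will be called \emph{controlled} if, for each $v\notin S$, the function $\Delta_v(T_v)u$ and all its derivatives are square-integrable.

Let $\Sigma$ consist of almost all places outside $S$. Let $\lambda=(\lambda_v)_{v\in\Sigma}$ be real numbers with $\Delta_{v_0}(\lambda_{v_0})\neq0$ for some $v_0\in\Sigma$. The $\lambda$-eigenspace in $L^2$ is cuspidal. Indeed the continuous spectrum contains no eigenvectors, and the residual spectrum consists of theta representations (characters, for $PGL_2$), whose spherical vectors are killed by $\Delta_v(T_v)$; see \cite{KP}, Chapter II. For controlled $u$, let $u_\lambda$ be the projection of $\Delta_{v_0}(\lambda_{v_0})^{-1}\Delta_{v_0}(T_{v_0})u$ to this eigenspace. Then $u$ and $u_\lambda$ have the same integrals against smooth vectors of the eigenspace.

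\begin{lemma}\label{separate}
Let $u,u'$ be controlled functions on two of these groups. Suppose $\Wh_m(Q(T)u)=\Wh_{m'}(Q(T)u')$ for every polynomial $Q$ in the $T_v$, $v\in\Sigma$. Then $\Wh_m(u_\lambda)=\Wh_{m'}(u'_\lambda)$.
\end{lemma}

\begin{proof}
After applying $\Delta_{v_0}(T_{v_0})$ we may assume that $u,u'$ are smooth vectors of $L^2$. Let $\mathcal E$ be the joint spectral measure of the bounded commuting operators $T_v$. At a fixed level, Sobolev's inequality gives $\Wh_m(\cdot)=\langle D\,\cdot,e\rangle$ for some $e\in L^2$ and some differential operator $D$, which commutes with $\mathcal E$. So $B\mapsto\Wh_m(\mathcal E(B)u)$ is a complex measure on a product of compact intervals, with moments $\Wh_m(Q(T)u)$. By the Stone--Weierstrass theorem it equals the measure attached to $u'$. Compare the masses at $\lambda$.
\end{proof}

We use Flicker's multiplicity one and strong multiplicity one theorems (\cite{Fl}, Section 5): two irreducible genuine cuspidal subspaces for $GL_2^{(n)}$ with the same central character, whose local components agree almost everywhere, coincide. The passage to $SL_2$ is modelled on \cite{GPS}.

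\begin{lemma}\label{mult}
Irreducible cuspidal subspaces $\sigma,\sigma'$ for $G^{(n)}$ which have the same central character and the same $T_v$-eigenvalue for almost all $v$ are equal.
\end{lemma}

\begin{proof}
Enlarge $S$ so that the eigenvalues agree outside $S$ and the ring $O_S$ of $S$-integers is principal. Then $K^S$-invariant automorphic functions on $GL_2^{(n)}$ are functions on $GL_2(O_S)\backslash GL_2^{(n)}(F_S)$. By class field theory, a unit of $O_S$ which is a square in $F_S$ is a square.

Let $Z\supset Z_0$ be the inverse images of the groups of scalars $F_S^\times\supset F_S^{\times\nu}$. Then $Z$ commutes with $G^{(n)}(F_S)$, and $Z_0$ is central in $Z$ and contains the center of $G^{(n)}(F_S)$. Extend the common central character to a unitary character $\omega$ of $Z_0$ trivial on $Z_0\cap O_S^\times$. Let $\tilde\omega$ be the left $O_S^\times$-invariant extension of $\omega$ to $Z$ supported on $O_S^\times Z_0$. For a $K^S$-invariant $f$ in $\sigma$ or $\sigma'$ put
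$$f^+(\delta zg)=\tilde\omega(z)f(g),\qquad \delta\in GL_2(O_S),\ z\in Z,\ g\in G^{(n)}(F_S),$$
and extend by zero. This is a well-defined cuspidal function.

The spherical Hecke algebra of $GL_2^{(n)}$ is generated by the center and the double coset of $\diag(\vp^n,1)=\vp^\nu d(\vp^\nu)$. Hence $f^+$ is an eigenfunction, with eigenvalues depending only on $\omega$ and those of $f$. By Flicker's theorems all the $f^+$ lie in one irreducible space $\Pi$.

Conjugation by $g$ multiplies $\omega$ by the character $t^\nu\mapsto(t,\det g)_2$. So the stabilizer of $\omega$ is the subgroup $Z\,G^{(n)}(F_S)$, which has finite index. By Clifford theory it acts irreducibly on the $\omega$-eigenspace of $\Pi^{K^S}$. This space contains every $f^+$, and restriction to $G^{(n)}$ gives $\sigma=\sigma'$.
\end{proof}

\section{Theta Representations}

\subsection{The Cubic Theta Representation}
Let $n=6$, and let $\Theta^{(3)}$ be the theta representation of $H^+$ on which the scalars act trivially. It is globally generic and has a unique Whittaker model at every place (\cite{KP}, Theorem II.2.5, with $c=2$). Its constant term satisfies $\theta_N(a(t^3)g)=|t|\theta_N(g)$. We identify a Whittaker function $W$ with its Kirillov function $\xi(x)=W(a(x))$. Then
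\begin{equation}\label{kirillov}
a(t)\xi(x)=(x,t)_3^2\,\xi(xt),\qquad d(t)\xi(x)=(x,t)_3\,\xi(xt^2).
\end{equation}
For $v\notin S$ the normalized spherical vector is
\begin{equation}\label{tau}
\xi_0(\vp^ju)=q^{-j/2}\rho(u)^{-j}\tau_j,\qquad \tau_{3l}=q^{l/2},\quad\tau_{3l+1}=q^{l/2}\g(\bar\rho),\quad\tau_{3l+2}=0
\end{equation}
for $l\ge0$, with $\tau_j=0$ for $j<0$. This is \cite{KP}, Theorem I.4.2. In our conventions it follows from \eqref{rec}, the eigenvalue $q^{1/2}+q^{-1/2}$, and the periodicity $\tau_{j+3}=q^{1/2}\tau_j$.

Let $m$ be a squarefree nonsquare and $E=F(\sqrt m)$. Put
$$\psi_E(x)=\psi\big(\operatorname{tr}_{E/F}(x/2\sqrt m)\big).$$
This character has conductor the ring of integers at every place of $E$ outside $S$, including the ramified ones. So \eqref{tau} describes the spherical vector $\xi_0^E$ of the cubic theta representation of $E$ in its $\psi_E$-model. For $t\in F_v^\times$ we have $(x,t)_{3,E}=(N_{E/F}x,t)_3$. Hence the cover $H^+$ over $E$ restricts to $H^-$ over $F$.

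Suppose $m=\mu\kappa^2$, and identify $E\otimes F_S$ with $E_\mu=F_S[\sqrt\mu]$ by $\sqrt m=\kappa\sqrt\mu$. Let $\mathcal M_\mu$ be the Whittaker model of the theta representation over $E_\mu$ for the character $\psi(\operatorname{tr}(x/2\sqrt\mu))$. This space does not depend on $m$. For $W\in\mathcal M_\mu$ we define $\theta_m(\cdot\,;W)$ to be the cubic theta function of $E$ whose $\psi_E$-Whittaker function is $W(a(1/\kappa)g)$ at $S$ and is the normalized spherical one elsewhere.

\subsection{The Double Cover of $GL_3$}
Let $n=4$, so that $-1$ is a square. We use the standard double cover of $GL_3$ \cite{KP,BLS}, which restricts to Kubota's on the $GL_2$ blocks. Let $e_i(t)$ be the lift of the diagonal matrix with $t$ in position $i$ and $1$ elsewhere. Each $e_i$ is a homomorphism, the permutation matrices permute them, and $e_i(t)$, $e_k(t')$ have commutator $(t,t')_2$ for $i\ne k$. The elements $z(t)=e_1(t)e_2(t)e_3(t)$ are central.

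Let $\Theta$ be the theta representation on which $z(t)$ acts by $\gamma(t)$. On its constant term along the maximal unipotent subgroup $U$, the element $e_1(t_1^2)e_2(t_2^2)e_3(t_3^2)$ acts by $|t_1/t_3|$. For $v\notin S$ the component $\Theta_v$ is not generic, and up to scalars it has a unique functional $L$ with $L(u\xi)=\psi(u_{23})L(\xi)$ for $u\in U$. See \cite{KP,FKS} and \cite{BG}, Section 1. If $\xi_0$ is the spherical vector and $L(\xi_0)=1$, then
\begin{equation}\label{semi}
L(e_1(t)\xi)=|t|^{1/2}L(\xi),\qquad L(e_2(\vp^l)\xi_0)=1_{l\ge0,\ l\text{ even}}.
\end{equation}

Since a sign matters here, we check \eqref{semi}. By uniqueness $e_1(\vp)$ acts on $L$ by $\pm q^{-1/2}$, so $e_2(\vp)e_3(\vp)$ acts by $\pm q^{1/2}\g(\chi)$. The values $L_l=L(e_2(\vp^l)\xi_0)$ vanish for $l<0$, and for odd $l$ by commutation with $e_1(O^\times)$. The Hecke operator $e_2(\vp^2)$ of the lower block has eigenvalue $q^2+q$. It gives
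$$q^2L_2\pm qL_0=(q^2+q)L_0,\qquad q^2L_{l+2}+qL_{l-2}=(q^2+q)L_l\quad(l\ge2).$$
The exponent of the constant term forces $L_{2l}$ to be eventually constant. So it is constant, and the sign is $+$.

Following \cite{FKS}, put $\Phi_\xi(a,b)=L(w_ax_+(b/a)\xi)$ for $a\ne0$, with $G^{(2)}$ in the upper left block. Let $t$ be whichever of $a,b$ has the larger absolute value. Then \eqref{iwasawa} and \eqref{semi} give
\begin{align}
\Phi_{\xi_0}(a,b)&=|t|^{-1/2}(a,t)_2\,1_{v(t)\ge0,\ v(t)\text{ even}},\label{Phi0}\\
\Phi_{e_1(\vp^i)e_2(\vp^k)\xi}(a,b)&=q^{-(i+k)/2}(a,\vp)_2^k\,\Phi_\xi(a\vp^i,b\vp^k).\label{Phid}
\end{align}

Consider the symmetric square representation given by
$$x_+(x)\mapsto\begin{pmatrix}1&x&x^2/2\\&1&x\\&&1\end{pmatrix},\qquad w_1\mapsto\begin{pmatrix}&&1/2\\&-1&\\2&&\end{pmatrix},\qquad a(t)\mapsto\diag(t^2,t,1).$$
It has Dynkin index $4$, so on $SL_2(F_v)$ it lifts uniquely to the double cover. Extend the lift to a homomorphism $j$ on $GL_2=SL_2\rtimes\{a(t)\}$ by $j(a(t))=e_1(t^2)e_2(t)$. Conjugating by $j(w_1)$ gives $j(\diag(1,t))=e_3(t^2)e_2(t)$. Thus $j(tI)=z(t^2)$, which acts trivially on $\Theta$. One sees on generators that $j$ respects the rational points and the groups $K_v$. Hence $\theta\circ j$ is an automorphic function on $PGL_2$ for every $\theta\in\Theta$.

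\section{Whittaker Coefficients of the Restrictions}

\subsection{The Sextic Case}
For $\Xi=\phi\otimes\xi$, let $\vartheta(\Xi)$ be the product of the Jacobi theta function $\sum_{t\in F}(g\phi)(t)$ and the cubic theta function with Kirillov function $\xi$. It is a function on $G^{(6)}$. We extend linearly, and write $\Xi(t,y)=\phi(t)\xi(y)$. Let $m$ be a squarefree nonsquare, and let $\theta^E$ be the cubic theta function of $E$ with Kirillov function $\xi^E$. The Fourier expansions give
\begin{equation}\label{exp6}
\Wh_m(\vartheta(\Xi))=\sum_{t\in F}\Xi(t,m-t^2),\qquad \Wh_1(\theta^E|_{H^-})=\sum_{t\in F}\xi^E(t+\sqrt m).
\end{equation}
For the second identity note that $\psi_E((t+l\sqrt m)y)=\psi(ly)$ for $y\in\A$.

\subsection{The Quartic Case}
Let $\theta_\xi\in\Theta$. Let $V$ be the group of elements $u(z,y)\in U$ with $u_{12}=0$, $u_{13}=z$, $u_{23}=y$, and let $\theta_{a,b}$ be the coefficient of $\theta_\xi$ along $V$ for the character $\psi(az+by)$. Since $\Theta$ is not generic, $\xi\mapsto\theta_{0,1}(1)$ is a global functional of the type $L$. It is nonzero, since otherwise $V(\A)$ would act trivially. It is therefore the product of a functional $L_S$ and the local functionals outside $S$. We use $L_S$ to define $\Phi$ at $S$. By automorphy, $\theta_{a,b}(x_+(x))=\Phi_\xi(a,b+ax)$ for $a\neq0$.

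The element $u(z,y)$ multiplies $\Phi_\xi(a,b)$ by $\psi(az+by)$. Call $\xi_S$ \emph{regular} if it is a finite sum of convolutions of vectors with Schwartz functions on $V(F_S)$ whose Fourier transforms lie in $C_c^\infty(F_S^\times\times F_S)$. For such a vector all the $\theta_{0,b}(x_+(x))$ vanish. Hence
$$\theta_\xi(j(x_+(x)))=\sum_{a\in F^\times,\ b\in F}\psi(ax^2/2+bx)\,\Phi_\xi(a,b+ax).$$
Multiply by $\psi(-x)$, integrate, and collapse the sum over $b$ by $x\mapsto x-b/a$. Using the product formula and $\psi(1/4a)=1$, we obtain
\begin{equation}\label{exp4}
\Wh_1(\theta_\xi\circ j)=\sum_{a\in F^\times}J(a;\xi_S)\prod_{v\notin S}J(a;\xi_v),
\end{equation}
where
$$J(a;\xi)=|a|^{-1}\int\Phi_\xi(a,b)\,\psi\Big(\frac{2b^2-4b+1}{4a}\Big)\,db .$$
Locally $J(a;j(x_+(x))\xi)=\psi(x)J(a;\xi)$. At each point $(a,b)$ some $\Phi_\xi$ is nonzero. By a partition of unity, every function in $C_c^\infty(F_S^\times\times F_S)$ is therefore $\Phi_{\xi_S}$ for a regular $\xi_S$. So \emph{every function in $C_c^\infty(F_S^\times)$ is $J(\cdot\,;\xi_S)$ for a regular $\xi_S$}.

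On the other side, let $\Psi=\Psi_S\otimes\bigotimes_{v\notin S}\Psi_v$ be a smooth function on $G^{(4)}(\A)$, compactly supported modulo $N(\A)$, with $\Psi(x_+(y)g)=\psi(my)\Psi(g)$. Call $\Psi_S$ \emph{regular} if it is supported in the big cell at each place of $S$. In that case the Poincar\'e series $P_\Psi(g)=\sum_{N(F)\backslash G(F)}\Psi(\delta g)$ satisfies
\begin{equation}\label{kuz}
\Wh_m(P_\Psi)=\sum_{c\in F^\times}I_m(c;\Psi_S)\prod_{v\notin S}I_m(c;\Psi_v),\qquad I_m(c;\Psi)=\int\Psi(w_{mc}\,x_+(y/m))\,\psi(-y)\,dy.
\end{equation}
Moreover $I_m(\cdot\,;\Psi_S)\in C_c^\infty(F_S^\times)$.

\subsection{Growth}
\begin{lemma}\label{growth}
If the data are $K^S$-invariant, the functions $\vartheta(\Xi)$, $\theta^E|_{H^-}$, $P_\Psi$ are controlled. So is $(\chi_m\circ\det)(\theta\circ j)$ whenever it is $K^S$-invariant.
\end{lemma}

\begin{proof}
The function $P_\Psi$ has compact support. In the other cases replace each theta function by its constant term along the maximal unipotent subgroup. On a Siegel set this changes the function, and each derivative, by a rapidly decreasing term.

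What remains is left $N(\A)$-invariant. By the exponents recorded above it satisfies $f_{l+3}=q^{-1/2}f_l$ in the first two cases. In the last it is multiplied by $q^{-2}$ under left translation by $a(\vp^2)$. In each case $\Delta_v(T_v)$ kills it.
\end{proof}

\section{Some Local Computations}

\subsection{The Sextic Case}
Let $\phi_0$ be the characteristic function of $O$.

\begin{proposition}\label{local6}
Let $v\notin S$ and $v(m)\in\{0,1\}$. For every polynomial $Q$ and every $t\in F_v$ with $t^2\ne m$,
$$\big(Q(T)(\phi_0\otimes\xi_0)\big)(t,m-t^2)=\big(Q(T)\xi_0^E\big)(t+\sqrt m).$$
Here $T$ is the operator of $G^{(6)}(F_v)$ on the left and that of $H^-(F_v)$ on the right.
\end{proposition}

\begin{proof}
Put $x=t+\sqrt m$, $y=m-t^2=-N_{E/F}x$, $r=v(y)$ and $w=\rho(y\vp^{-r})$. Take $\vp=m$ if $v(m)=1$. We apply Lemma~\ref{hecke} to the functions $h\mapsto(h\xi_0^E)(x)$ and $g\mapsto(g(\phi_0\otimes\xi_0))(t,y)$. Write their sequences $f_j$ as $|y|^{1/2}q^{-j/2}A_j$ and $|y|^{1/2}q^{-j/2}B_j$. By \eqref{weil}, \eqref{kirillov} and \eqref{tau},
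$$B_j=w^{-j-r}\tau_{r+2j}\qquad(j\ge0).$$
The factor $\phi_0(t\vp^j)$ is omitted because $r+2j<0$ whenever it vanishes. It suffices to take $Q=P_k$. In each case below $A_0=B_0$ is immediate, so let $k\ge1$.

Suppose first that $m$ is a unit, and put $\beta=\chi(m)\bar\rho(4m)\tau_1^2$. We must show that
\begin{equation}\label{need}
A_{3k}+q^{1/2}\tau_1A_{3k-2}=B_{3k}+\beta B_{3k-1}.
\end{equation}
At a place $v'$ of $E$ over $v$ write $x=\vp^{r'}u'$. This place contributes $\rho_{v'}(u')^{j-r'}\tau^{v'}_{r'+j}$ to $A_j$, where $\rho_{v'}$ is $\rho$ composed with the local norm. If $v$ splits, $\tau_1^{v'}=\bar\rho(2\sqrt m)\tau_1$. If $v$ is inert, the Hasse--Davenport lifting relation gives $\tau_1^{v'}=-\bar\rho(4m)\tau_1^2$. In both cases $\tau^E_i=\prod_{v'}\tau^{v'}_i$ equals $q^l$, $\beta q^l$, $0$ for $i=3l$, $3l+1$, $3l+2$.

If $r\le0$, then $r=-2s$ and $\vp^sx$ is a unit. So $A_j=w^{j+s}\tau^E_{j-s}$. With $i=3k-s$, equation \eqref{need} becomes
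$$w^s\tau_i^E+q^{1/2}\tau_1w^{s+1}\tau^E_{i-2}=w^{2s}\tau_{2i}+\beta w^{2s+1}\tau_{2i-2}.$$
Both sides vanish for $i<0$. For $i=3l$, $3l+1$, $3l+2$ with $l\geq 0$ they are both equal to
$$q^l\big(1+1_{l>0}\,q^{-1/2}\beta\tau_1w\big),\qquad q^l\beta w^2,\qquad q^{l+1/2}\tau_1w^2$$
respectively.

If $r>0$, then $v$ splits. One component of $x$ has valuation $r$, and the other is congruent to $\pm2\sqrt m$. Thus $A_j=w^{j-r}\bar\rho(4m)^j\tau_j\tau_{r+j}$, and both sides of \eqref{need} equal
$$q^kw^{-r}\big(\tau_r+q^{-1/2}\beta w\,\tau_{r+1}\big).$$

Now suppose $m=\vp$, and use the uniformizer $\sqrt m$ of $E_v$. Since $\psi_E(u/\sqrt m)=\psi(u/\vp)$ for $u\in O$, the sequence $\tau_j$ is the same for $E_v$ and $F_v$. Write $x=(\sqrt m)^ru$. Then $w=\rho(u)^2$ and
$$A_j=\rho(u)^{2j-r}\tau_{r+2j}=w^{j+r}\tau_{r+2j}.$$
So $A_j$ is obtained from $B_j$ by inverting $w$. Cases (ii) and (iii) of Lemma~\ref{hecke} have the same $b$ and $\beta$. Hence we must show that
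$$w^{r}\tau_i+q^{1/2}\tau_1w^{r+1}\tau_{i-4},\qquad i=r+6k,$$
is unchanged by $w\mapsto w^{-1}$. If $r=1$, then $w=1$. Otherwise $r$ is even. For $i\equiv0$ or $2\bmod 3$ the expression does not involve $w$. For $i\equiv1$ we have $i\neq1$, so $\tau_i=q^{1/2}\tau_1\tau_{i-4}$ and the expression is $(w+w^2)\tau_i$.
\end{proof}

\begin{lemma}\label{bad6}
Let $\Xi_S$ be a finite sum of pure tensors over the places of $S$. There is $W\in\mathcal M_\mu$ with $W(a(t+\sqrt\mu))=\Xi_S(t,\mu-t^2)$ whenever $\mu-t^2\in F_S^\times$.
\end{lemma}

\begin{proof}
We work at one place, with the function $B(t)=\phi(t)\xi(\mu-t^2)$. A Kirillov space contains the Schwartz functions vanishing near the non-invertible elements. This suffices if $\mu$ is not a square.

Otherwise put $\delta=2\sqrt\mu$, and let $x_1=t+\sqrt\mu$, $x_2=t-\sqrt\mu$ be the two components. It is enough to match $B$ near $x_1=0$ and, symmetrically, near $x_2=0$. Near $x_1=0$ the factor $\phi(t)$ is supplied by a function of $x_2$ in $C_c^\infty(F_v^\times)$. So we need $\xi(x_1(\delta-x_1))$ to agree near $0$ with a Kirillov function for $\psi(\cdot/\delta)$.

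At a finite place it equals $\xi(\delta x_1)$ near $0$. By \eqref{kirillov} this is the Kirillov function of $g\mapsto W_\xi(a(1/\delta)\,g\,a(\delta^2))$, where $W_\xi$ is the Whittaker function of $\xi$. At a complex place $\Theta^{(3)}_v$ is an irreducible principal series with exponents $1/3$ and $2/3$. Its Kirillov space is $|x|^{1/3}\mathcal S(\mathbb C)+|x|^{2/3}\mathcal S(\mathbb C)$, and germs of this form are preserved by holomorphic changes of variable.
\end{proof}

\subsection{The Quartic Case}
Let $v\notin S$ and $v(m)\in\{0,1\}$. Let $\Psi^m$ be supported on $\mu_4N K_v$, with $\Psi^m(x_+(y)k)=\psi(my)$.

Put $\xi_1=e_1(\vp)\xi_0$. Under the Iwahori subgroup $\mathcal I\subset GL_2(O)$ with upper right entry divisible by $\vp$, acting through $j$, this vector transforms by $\chi\circ\det$. So
$$\xi^\natural=\sum_{k\in GL_2(O)/\mathcal I}\chi(\det k)\,j(k)\xi_1$$
transforms by $\chi\circ\det$ under all of $GL_2(O)$.

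\begin{proposition}\label{local4}
Let $a\in F_v^\times$.
\begin{enumerate}
\item If $m$ is a unit, then $I_m(8a;Q(T)\Psi^m)=J(a;Q(\chi(m)T)\xi_0)$ for every polynomial $Q$.
\item If $v(m)=1$, then $I_m(8a;\Psi^m)=q^{-1/2}J(a;\xi^\natural)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $a=\vp^r\epsilon$ with $\epsilon$ a unit, $c=8a$, and $p(b)=(4(b-1)^2-2)/c$. The latter is the phase in $J$. Since $(1+\sqrt{-1})^2=2\sqrt{-1}$, we have $\eta(-4)=1$ and $\eta(-1)=\chi(2)$. For $r\ge1$ put
$$\mathcal G^\pm=q^r\psi(\pm2/c)\int_O\psi(z^2/c)\,dz=q^{r/2}\big(\g(\chi)\chi(2\epsilon)\big)^r\psi(\pm2/c).$$

\emph{The Kloosterman integrals.} Let
$$\mathcal K_s=q^r\int_{O^\times}\eta(u)^{-s}\psi\big(-(u+u^{-1})/c\big)\,du.$$
For $r\ge2$ only $u\equiv\pm1\bmod\vp$ contribute. The substitution $u=\pm x^2$, $z=x-x^{-1}$ gives
\begin{equation}\label{salie}
\mathcal K_s=\mathcal G^-+\chi(2)^s\mathcal G^+ .
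\end{equation}
For $r=1$ and $s=2$ this also holds, by Sali\'e's formula.

Take $m=1$, and let $\delta_l$ be the function in case (iv) of Lemma~\ref{hecke} with $f_l=1$ and all other terms zero. By \eqref{iwasawa}, $I_1(c;\delta_l)$ is zero for $r<-l$ and is $q^r\eta(8\epsilon)^l$ for $r=-l$. For $r>-l$ it is
$$q^r\eta(-1)^{rl}\eta(-8\epsilon)^l\int_{O^\times}\eta(u)^{-r-l}\psi\Big(-\frac{\vp^lu+\vp^{-l}u^{-1}}{c}\Big)\,du .$$
For $l=0$ this is $\mathcal K_r$. For $l\ge1$ it vanishes if $r+l\ge2$, and equals $q^{r-1/2}\g(\eta)\eta(2\epsilon)^{l+1}$ if $r+l=1$. By \eqref{rec}, for $k\ge1$,
$$P_k(T)\delta_0=\chi(2)^k\big(\delta_{2k}+q^{-1/2}\,\overline{\g(\eta)}\,\delta_{2k-1}\big).$$
Therefore
\begin{equation}\label{table}
I_1(c;P_k(T)\delta_0)=\chi(\epsilon)^kq^{-2k}\cdot\begin{cases}1&r+2k=0,\\ q^{1/2}\big(\g(\eta)\eta(2\epsilon)+\g(\bar\eta)\bar\eta(2\epsilon)\big)&r+2k=1,\\ q&r+2k=2,\\0&\text{otherwise.}\end{cases}
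\end{equation}

\emph{The theta integrals.} Put
$$M^s_l=q^r\int_{v(b)=l}|b|^{-1/2}\chi(b\vp^{-l})^s\psi(p(b))\,db,\qquad \Sigma^s(l_0)=\sum_{l\ge l_0,\ l\equiv l_0\,(2)}M^s_l .$$
Let $(i,k)$ be $(2k,k)$ with $k\ge0$, or $(1,0)$, or $(-1,-1)$. By \eqref{Phi0} and \eqref{Phid},
\begin{equation}\label{JM}
J\big(a;e_1(\vp^i)e_2(\vp^k)\xi_0\big)=1_{r+i\ge0}\;q^{-i/2}\chi(\epsilon)^k\,\Sigma^{r+i}(-k).
\end{equation}
Indeed the integrands agree on $v(b)<r+i-k$. On the complementary ball $\psi(p(b))$ is constant, and the two integrands have the same mean.

We need three evaluations.
\begin{itemize}
\item[(a)] If $\psi\circ p$ equals a constant $\zeta$ on $v(b)\ge l_0$, then $\Sigma^s(l_0)$ is $\zeta q^{r-l_0/2}$ for even $s$ and $0$ for odd $s$.
\item[(b)] $M_l^s=0$ if $l<0$ and $r-2l\ge2$. Also $M_0^s=\mathcal G^-$ if $r\ge2$.
\item[(c)] If $1\le l_0\le r$, then $\Sigma^s(l_0)$ is $q^{r/2}(\g(\chi)\chi(\epsilon))^s\psi(2/c)$ when $l_0\equiv r+s\bmod2$, and $0$ otherwise.
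\end{itemize}
Part (a) is a geometric series. Part (b) holds because $b=1$ is the only critical point of $p$. For (c), substitute $b'=b-b^2/2$ to get
$$M^s_l=q^{r-l/2}\psi(2/c)\int_{O^\times}\chi(u)^s\psi(\vp^{l-r}u/\epsilon)\,du\qquad(l\ge1).$$
For odd $s$ only $l=r-1$ survives, and it gives a Gauss sum. For even $s$ the integral is $1-q^{-1}$, $-q^{-1}$, $0$ according as $l\ge r$, $l=r-1$, $l<r-1$. Summing gives (c).

\emph{Part (1) for $m=1$, $Q=1$.} Both sides are $0$ for $r<0$ and $1$ for $r=0$. For $r\ge2$, (b) and (c) give $\Sigma^r(0)=\mathcal G^-+\chi(2)^r\mathcal G^+=\mathcal K_r$. For $r=1$, put $z=2b-2$ on the theta side and replace $u$ by $-u^{-1}$ in $\mathcal K_1$. The equality then follows from the identity in the residue field
\begin{equation}\label{finite}
\sum_{u+u^{-1}=y}\eta(u)=\sum_{z^2-2=y}\chi(z+2).
\end{equation}
For $y=\pm2$ this is clear. For other $y$, the left side vanishes unless $y=x^2+x^{-2}$ for some $x$, since $\eta(u)+\eta(u^{-1})=0$ for nonsquare $u$. The right side vanishes unless $y\pm2$ are both squares, since $\chi(2+z)\chi(2-z)=\chi(y-2)$. These two conditions are equivalent, and when they hold both sides equal $2\chi(x)$.

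\emph{Part (1) for $m=1$, $Q=P_k$, $k\ge1$.} Let $J_k=q^{k/2}J(a;j(\diag(\vp^k,1))\xi_0)$. The operator $T$ of $PGL_2$ acts on this sequence by $J_k\mapsto J_{k+1}+J_{k-1}$, with $J_{-1}=0$. So $J(a;P_k(T)\xi_0)=J_k-q^{-1}J_{k-2}$. By \eqref{JM},
$$J_k=1_{r+2k\ge0}\,q^{-k/2}\chi(\epsilon)^k\,\Sigma^r(-k)\qquad(k\ge0).$$
If $r+2k\ge4$ and $k\ge2$, the difference is a multiple of $M^r_{-k}$, which is zero. If $r+2k\ge4$ and $k=1$, it is zero by (b) and (c).

If $r+2k\le3$, then $J_{k-2}=0$ and $\psi\circ p$ is constant on $v(b)\ge2-k$. For $r+2k=3,2,0$, evaluations (a) and (b) give the values in \eqref{table}. For $r+2k=1$ only $M_{-k}^r$ remains, and
$$J_k=\chi(\epsilon)^kq^r\int_{O^\times}\chi(u)\psi\Big(\frac{u^2}{2\epsilon\vp}\Big)du=\chi(\epsilon)^kq^r\int_{O^\times}(\eta+\bar\eta)(x)\,\psi\Big(\frac{x}{2\epsilon\vp}\Big)dx .$$
This again agrees with \eqref{table}.

\emph{Part (1) in general.} Conjugation by $\diag(1,m)$ is an automorphism $\iota$ of $G^{(4)}$ with $\iota(x_+(y))=x_+(y/m)$, $\iota(w_c)=w_{mc}$ and $\iota(d(t))=(m,t)_4d(t)$. Thus $I_m(c;\Psi)=I_1(c;\Psi\circ\iota)$. For a unit $m$, the map $\iota$ preserves $K_v$ and multiplies $T$ by $\chi(m)$. This reduces us to $m=1$.

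\emph{Part (2).} By \eqref{iwasawa}, $I_m(c;\Psi^m)$ is $0$ for $r<-1$, is $q^{-1}$ for $r=-1$, and is $\mathcal K_{r+1}$ for $r\ge0$. The last vanishes at $r=0$. So by \eqref{salie},
\begin{equation}\label{Im}
I_m(c;\Psi^m)=q^{-1}1_{r=-1}+1_{r\ge1}\big(\mathcal G^-+\chi(2)^{r+1}\mathcal G^+\big).
\end{equation}
Representatives for $GL_2(O)/\mathcal I$ are $w_1$ and the $x_+(x)$ with $x\bmod\vp$. The matrix of $j(w_1)$ shows that $j(w_1)\xi_1=\chi(2)\xi_3$, where
$$\xi_3=e_3(\vp)\xi_0=\g(\chi)\,e_1(\vp^{-1})e_2(\vp^{-1})\xi_0 .$$
Hence $J(a;\xi^\natural)=qJ(a;\xi_1)+\chi(2)J(a;\xi_3)$. From \eqref{JM} and (a), (b), (c) we get
\begin{align*}
J(a;\xi_1)&=1_{r\ge-1}\,q^{-1/2}\Sigma^{r+1}(0)=q^{-1/2}\big(q^{-1}1_{r=-1}+1_{r\ge1}\mathcal G^-\big),\\
J(a;\xi_3)&=1_{r\ge1}\,q^{1/2}\g(\chi)\chi(\epsilon)\Sigma^{r-1}(1)=1_{r\ge1}\,q^{1/2}\chi(2)^r\mathcal G^+ .
\end{align*}
In the first line, for $r=1$, one uses $\Sigma^2(0)=q\int_O\psi(p(b))\,db$. Comparison with \eqref{Im} completes the proof.
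\end{proof}

It remains to treat $v\in S$. Let $\sigma_v$ be a local component of a cuspidal representation of $G^{(4)}$. Its space of $\psi(\mu\,\cdot)$-Whittaker functionals is finite-dimensional (\cite{KP}, Section I.5), and has dimension at most one at a complex place. Let $\mathcal S_v$ be the space of smooth functions, compactly supported modulo $N$, which transform on the left by $\psi(\mu\,\cdot)$ and have the central character of $\sigma_v$. For $\Psi\in\mathcal S_v$ and Whittaker functionals $\ell,\ell'$ define $p_{\ell'}\Psi\in\sigma_v$ and $\mathcal B_\Psi$ by
$$\langle p_{\ell'}\Psi,f\rangle=\int_{N\backslash G}\Psi(g)\,\overline{\ell'(gf)}\,dg,\qquad \mathcal B_\Psi(\ell,\ell')=\ell(p_{\ell'}\Psi).$$

\begin{lemma}\label{bad4}
Every sesquilinear form on the space of Whittaker functionals is $\mathcal B_\Psi$ for some $\Psi\in\mathcal S_v$ supported in the big cell.
\end{lemma}

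\begin{proof}
Let $v$ be finite. If the assertion fails, there are independent $\ell_i'$ and nonzero $\ell_i$ such that $D(\Psi)=\sum_i\mathcal B_\Psi(\ell_i,\ell'_i)$ vanishes on the big cell. The map $p=(p_{\ell_i'})$ from $\mathcal S_v$ to a sum of copies of $\sigma_v$ is onto, so $D\ne0$. Since $D$ is supported on the Borel subgroup and is right $(N,\psi(\mu\,\cdot))$-equivariant, it is a nonzero multiple of $\Psi\mapsto\Psi(1)$. The kernel of $p$ is translation invariant and killed by $D$, so it is zero. This is impossible, as $\mathcal S_v$ is not admissible.

Let $v$ be complex and $\ell\ne0$. Suppose $\ell(p_\ell\Psi)=0$ for all $\Psi$ supported in the big cell. Translating by the torus, we see that the Kirillov function of $p_\ell\Psi$ vanishes, and so $p_\ell\Psi=0$. Then every Whittaker function vanishes on the big cell, which is dense. This contradicts $\ell\neq0$.
\end{proof}

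\section{Periods and Sextic Cusp Forms}

Let $n=6$. We write $\lambda_v$ for the eigenvalue of $T_v$ on the spherical vector of $\sigma$, and $\gamma_S=\prod_{v\in S}\gamma_v$.

\begin{theorem}\label{sextic}
Let $\sigma$ be an irreducible genuine cuspidal representation of $G^{(6)}(\A)$. Suppose that $\sigma$ is not orthogonal to all products $\vartheta(\Xi)$ with data unramified outside $S$, and that $\lambda_v\ne\pm(q^{1/2}+q^{-1/2})$ for some $v\notin S$. Let $f\in\sigma$ be $K^S$-invariant and finite under the maximal compact subgroup at infinity, and let $\mu\in F_S^\times$.

Then there are finitely many $W_i\in\mathcal M_\mu$ and $K^S$-invariant smooth cusp forms $\varphi_i$ on the cubic cover $H^+$, with $T_v\varphi_i=\lambda_v\varphi_i$ for all $v\notin S$, such that
$$a_f(m)=\gamma_S(\kappa)^{-1}\,\|m\|^{1/4}\sum_i\ \int\limits_{PGL_2(F)\backslash PGL_2(\A)}\theta_m(h;W_i)\,\varphi_i(h)\,dh$$
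for every squarefree nonsquare $m\in F^\times$ and every $\kappa\in F_S^\times$ with $m=\mu\kappa^2$.
\end{theorem}

\begin{proof}
Let $\Xi$ be the tensor product of a vector $\Xi_S$ with the unramified vectors. The map taking $\Xi_S$ to the projection of $\vartheta(\Xi)$ to $\sigma$ is nonzero and $G^{(6)}(F_S)$-equivariant. By irreducibility there is a finite sum of pure tensors $\Xi_S$ whose image is $f$. We may assume that it has the central character of $\sigma_S$. Then $\vartheta(\Xi)_\lambda=f$ by Lemma~\ref{mult}. Choose $W$ as in Lemma~\ref{bad6}. Neither $\Xi_S$ nor $W$ depends on $m$.

Given $m=\mu\kappa^2$, put
$$u=\gamma_S(\kappa)\,|\kappa|_S^{1/2}\,R(d(\kappa)^{-1})\,\vartheta(\Xi),\qquad u'=\theta_m(\cdot\,;W)|_{H^-}.$$
We compare the terms indexed by $t$ in the two expansions \eqref{exp6}. Let $y=m-t^2$ and $x=t+\sqrt m$. By \eqref{weil} and \eqref{kirillov}, the factor at $S$ for $u$ is
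$$(y,\kappa)_3^{-1}\,\Xi_S(t/\kappa,y/\kappa^2).$$
For $u'$ it is
$$W(a(1/\kappa)a(x))=(x,\kappa)_{3,E}^2\,W(a(t/\kappa+\sqrt\mu)).$$
These agree, since $(x,\kappa)_{3,E}=(y,\kappa)_3$. By Proposition~\ref{local6}, the factors outside $S$ agree after any polynomial $Q(T)$ is applied. Thus $\Wh_m(Q(T)u)=\Wh_1(Q(T)u')$ for all $Q$. Lemmas~\ref{separate} and \ref{growth} give $\Wh_m(u_\lambda)=\Wh_1(u'_\lambda)$. Since $\|m\|=|\mu|_S|\kappa|_S^2$, this says that
$$a_f(m)=\gamma_S(\kappa)^{-1}\,|\mu|_S^{1/4}\,\|m\|^{1/4}\,\Wh_1(u'_\lambda).$$

By the theorem of Dixmier and Malliavin \cite{DM}, $W$ is a finite sum $\sum_iR(\alpha_i)W_i$, with test functions $\alpha_i$ on $H^-(F_S)$. The functional $\Wh_1\circ R(\alpha_i)$ is bounded on the $\lambda$-eigenspace of $L^2$. It is given by pairing with a smooth cuspidal vector $\varphi_i'$ of that eigenspace. So
$$\Wh_1(u'_\lambda)=\sum_i\int\theta_m(h;W_i)\,\overline{\varphi'_i(h)}\,dh.$$
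Take $\varphi_i=|\mu|_S^{1/4}\,\overline{\varphi_i'}$.
\end{proof}

The hypotheses are not vacuous.

\begin{proposition}
Infinitely many $\sigma$ satisfy the hypotheses of Theorem~\ref{sextic} for a suitable $S$.
\end{proposition}

\begin{proof}
Fix $v\notin S$, and let $K'$ be the conjugate of $K_v$ by $a(\vp^{-1})$. It acts on the functions on $O/\vp$ by the Weil representation of $SL_2(\mathbb F_q)$. The $K'$-span of the cubic vector $\xi_0$ is the principal series of $SL_2(\mathbb F_q)$ induced from a cubic character. The tensor product of these two is induced from a representation of the Borel subgroup in which a nontrivial character of $N$ occurs. By Frobenius reciprocity it contains a cuspidal representation of $SL_2(\mathbb F_q)$. A nonzero vector $\Xi_v$ in the latter generates a supercuspidal representation.

At a second place $v'\notin S$ take $\Xi_{v'}=\Delta_{v'}(T_{v'})(\phi_0\otimes\xi_0)$. This is nonzero by the proof of Proposition~\ref{local6} with $s=6$. Choose $(t,y)\in F\times F^\times$ at which $\Xi_v$ and $\Xi_{v'}$ do not vanish. Choose the remaining data so that this is the only nonzero term of $\Wh_{t^2+y}(\vartheta(\Xi))$.

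Then $\vartheta(\Xi)$ is a nonzero cuspidal function. Any $\sigma$ occurring in it is supercuspidal at $v$ and has $\Delta_{v'}(\lambda_{v'})\ne0$. Varying $v$ gives infinitely many $\sigma$.
\end{proof}

{\bf Remark.} The character $\psi$ is arbitrary, so the Jacobi theta function of any square class may be used. For $n=2$ the nonvanishing of Shintani's lift is governed by a central $L$-value. We expect the same of the hypothesis in Theorem~\ref{sextic}, but have not proved it.

\section{Periods and Quartic Cusp Forms}

Let $n=4$. For squarefree $m$, let $\chi_m=(m,\cdot)_2$, and let $e_m$ be the adelic element equal to $e_1(m)$ at the places $v\notin S$ dividing $m$ and to $1$ elsewhere.

\begin{theorem}\label{quartic}
Let $\sigma$ be an irreducible genuine cuspidal representation of $G^{(4)}(\A)$ with $\lambda_v\ne\pm(q^{1/2}+q^{-1/2})$ for infinitely many $v$. There is a unique cuspidal representation $\pi$ of $PGL_2(\A)$ with $T_v$-eigenvalue $\lambda_v$ for almost all $v$.

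Let $f\in\sigma$ be smooth and $K^S$-invariant, and let $\mu\in F_S^\times$. Then there are finitely many $K^S$-invariant vectors $\theta_i\in\Theta$ and $\varphi_i\in\pi$ such that
$$|a_f(m)|^2=\|m\|^{-1/2}\prod_{\substack{v\notin S\\ v\mid m}}(q_v+1)\ \sum_i\ \int\limits_{PGL_2(F)\backslash PGL_2(\A)}\theta_i(j(h)e_m)\,\varphi_i(h)\,\chi_m(\det h)\,dh$$
for every squarefree $m\in F^\times$ lying in $\mu F_S^{\times2}$.
\end{theorem}

\begin{proof}
By Lemma~\ref{bad4} there is a regular $\Psi_S$, with the central character of $\sigma_S$, such that
$$\mathcal B_{\Psi_S}(\ell,\ell')=|\mu|_S\,\ell(f)\,\overline{\ell'(f)}$$
for all $\psi(\mu\,\cdot)$-Whittaker functionals $\ell,\ell'$ on $\sigma^{K^S}$. Choose a regular $\xi_S$ with $J(a;\xi_S)=I_\mu(8a;\Psi_S)$. These choices do not depend on $m$.

Let $m=\mu\kappa^2$. Let $P$ be the Poincar\'e series formed from $g\mapsto\Psi_S(d(\kappa)gd(\kappa)^{-1})$ at $S$ and from $\Psi^m$ elsewhere. Its factor at $S$ in \eqref{kuz} is $I_\mu(c;\Psi_S)$. Let $\xi$ have components $\xi_S$ at $S$, $\xi^\natural$ at the places $v\notin S$ dividing $m$, and $\xi_0$ on the set $\Sigma$ of remaining places. Put
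$$u(h)=\chi_m(\det h)\,\theta_\xi(j(h)).$$
This function is $K^S$-invariant. For $v\in\Sigma$, applying $T_v$ to $u$ amounts to applying $\chi(m)T_v$ to $\xi$.

By \eqref{exp4}, \eqref{kuz} and Proposition~\ref{local4}, we have $\Wh_m(Q(T)P)=\|m\|^{-1/2}\Wh_1(Q(T)u)$ for every polynomial $Q$ in the $T_v$, $v\in\Sigma$. Lemmas~\ref{separate} and \ref{growth} give
\begin{equation}\label{key}
\Wh_m(P_\lambda)=\|m\|^{-1/2}\,\Wh_1(u_\lambda).
\end{equation}

By Lemma~\ref{mult}, $P_\lambda$ is the projection of $P$ to $\sigma$. The functional $\ell_m=\Wh_m\circ R(d(\kappa)^{-1})$ is a $\psi(\mu\,\cdot)$-Whittaker functional on $\sigma^{K^S}$. Unfold $P$ against $\sigma$, and conjugate by $d(\kappa)$, which scales the measure on $N(F_S)\backslash G(F_S)$ by $|\kappa|_S^2$. We find
$$\Wh_m(P_\lambda)=|\kappa|_S^2\,\mathcal B_{\Psi_S}(\ell_m,\ell_m)=\|m\|\,|\ell_m(f)|^2=|a_f(m)|^2 .$$

Some $\Wh_m$ is nonzero on $\sigma$, and any $m$ is squarefree once $S$ is large. So \eqref{key} shows that $\pi$ exists. By strong multiplicity one for $PGL_2$ it is unique, and $u_\lambda$ is always the projection of $u$ to $\pi^{K^S}$.

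Finally write $\xi_S=\sum_i j(\alpha_i)\xi_{S,i}$ by \cite{DM}. On $F_S^\times$ the character $\chi_m$ equals $(\mu,\cdot)_2$. So, as in the proof of Theorem~\ref{sextic}, there are $\varphi_i\in\bar\pi=\pi$, independent of $m$, with
$$\Wh_1(u_\lambda)=\sum_i\int\theta_{\xi_{S,i}\otimes\xi^S}(j(h))\,\varphi_i(h)\,\chi_m(\det h)\,dh .$$
Here $\xi^S$ is the component of $\xi$ outside $S$. At a place dividing $m$, each of the $q+1$ terms of $\xi^\natural$ gives the same integral as $\xi_1=e_1(m)\xi_0$, because $\varphi_i$ is spherical there. Let $\theta_i$ be the theta function with component $\xi_{S,i}$ at $S$ and $\xi_0$ elsewhere. Then \eqref{key} is the asserted formula.
\end{proof}

In particular the sum of periods in Theorem~\ref{quartic} is nonnegative for every $m$, and it vanishes exactly when $a_f(m)$ does.

\end{document}
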